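# Blow-up limits of U(2)-invariant Ricci flow: a proof of Appleton's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Appleton constructed four-dimensional Ricci flows that collapse a sphere of self-intersection $-k$ in finite time. For $k\ge3$ he conjectured that the singularity is modelled on his noncollapsed steady soliton on $\mathcal O(-k)$. We prove this for his whole class of initial data and for every blow-up sequence at the sphere. The main step is a classification of ancient solutions with no curvature sign assumption. For $k=2$ we show that all four blow-up limits on his list occur, so his Eguchi–Hanson singularities are never isolated.

## 1. Introduction

Let $M_k$ be the total space of $\mathcal O(-k)\to\mathbb{CP}^1$, with zero section $\Sigma$. We consider U(2)-invariant metrics
$$g=ds^2+a(s)^2\sigma^2+b(s)^2\pi^*g_{S^2(1/2)}\tag{1.1}$$
on $M_k\setminus\Sigma=(0,\infty)\times S^3/\mathbb Z_k$, where $\sigma$ is the Hopf one-form. Smoothness at $\Sigma$ means that $a$ is odd, $b>0$ is even, and $a_s(0)=k$. Put $Q=a/b$ and $b_0=b|_\Sigma$.

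A *flow* is a complete Ricci flow of the form (1.1) with bounded curvature on compact time intervals. Our hypothesis is that, for some constant $A$,
$$0\le b_s\le Q\le1,\qquad 0\le a_s\le A,\qquad a_s+2Q^2\ge A^{-1}.\tag{I}$$
The last inequality is a noncollapsing condition.

### Previous results

For each $k\ge3$, Appleton [A1] constructed a steady gradient soliton $\mathcal S_k$ on $M_k$ with $a\sim b\sim C\sqrt s$.

In [A2] he studied complete initial metrics with bounded curvature and positive injectivity radius such that $0\le b_s\le Q\le 1$, $a_s\geq0$, and $a_s$, $bb_{ss}$, $b$ are bounded. We call the resulting flows *Appleton flows*. Their initial data satisfy (I), because $a$ is nondecreasing and $b$ is bounded. He proved that for $k\ge2$ they form a Type II singularity at $\Sigma$ in finite time. Two questions remained.

* For $k\ge3$, he obtained an unidentified eternal limit along a special sequence of times. He conjectured that the blow-up limit is $\mathcal S_k$ [A2, §1].
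* For $k=2$, he proved that the limit at $\Sigma$ is the Eguchi–Hanson metric, and that at most three other limits exist. He left open whether all of them occur, or whether the singularity is "isolated" [A2, remark following Theorem 12.1 in §1].

Uniqueness of $\mathcal S_k$ among noncollapsed steady solitons of the form (1.1) was proved recently by Law [L], by Deng–Wang [DW], and by Ribeiro–Tran (see [L, §1]). Law also proved that $\mathcal S_k$ is stable under small perturbations lying in an exponentially weighted $L^2$ space. Appleton flows have cylindrical ends and are not such perturbations.

Bamler–Lai [BL] proved that ancient asymptotically cylindrical flows with dominant linear mode approach the Bryant model exponentially at spatial infinity. They classify these flows when the curvature operator is nonnegative. Since $\mathcal S_k$ has sectional curvatures of both signs, neither that classification nor Hamilton's Harnack inequality applies here.

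### New results

**Theorem 1.** *Let $k\ge3$, and let $g(t)$, $t\in[0,T)$, be a maximal flow on $M_k$ such that $g(0)$ satisfies* (I) *and $T<\infty$. This includes every Appleton flow. Then $b_0(t)^2=o(T-t)$, and for $o\in\Sigma$,*
$$(M_k,\;b_0(t)^{-2}g(t),\;o)\longrightarrow\mathcal S_k\qquad(t\nearrow T)$$
*in the smooth pointed sense, where $\mathcal S_k$ is scaled so that $b_0=1$.*

*More generally, suppose $b(x_i,t_i)\to0$, and rescale the flow parabolically by $b(x_i,t_i)^{-2}$ around $(x_i,t_i)$. If $b(x_i,t_i)/b_0(t_i)$ is bounded, a subsequence converges to the flow of a multiple of $\mathcal S_k$. If this ratio tends to infinity, the sequence converges to the round shrinking cylinder $\mathbb R\times S^3/\mathbb Z_k$.*

**Theorem 2.** *Let $k\ge3$. An ancient flow on $M_k$ that satisfies* (I) *with a fixed $A$ is, up to scaling, the steady soliton $\mathcal S_k$.*

**Theorem 3.** *Every Appleton flow on $M_2$ has each of the following as a blow-up limit: the Eguchi–Hanson metric, the flat cone $\mathbb R^4/\mathbb Z_2$, the $\mathbb Z_2$-quotient of the Bryant soliton, and the shrinking cylinder $\mathbb R\times\mathbb{RP}^3$.*

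All flows here are noncompact and symmetric. We do not determine the blow-up rate.

### Method

We start from the idea behind Di Giovanni's rigidity theorem for Taub-NUT [DG], which develops an argument of [A2]. One passes to a limit flow on which a scale-invariant quantity attains its extremum. Degeneration is prevented by weighting the quantity with a power of a degenerating first-order quantity.

In [DG] and [A2] this leads to the hyperkähler equations. The soliton $\mathcal S_k$ satisfies no such equations. We instead apply the method on necks, using powers of the slope of the neck as weights (§4). This produces a conserved length scale (§5) and a decay rate strong enough to renormalize Perelman's energy (§6). Monotonicity of that energy forces the flow to be a soliton. A renormalized energy for perturbations of a given steady soliton was introduced by Haslhofer [H].

### Quoted results

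We use Shi's existence theorem and derivative estimates [S], uniqueness of the flow [CZ], and the following facts.

* **(F1)** Complete ancient Ricci flows have $R\ge0$ [C].
* **(F2)** A nonflat complete ancient flow that has bounded nonnegative curvature operator and is $\kappa$-noncollapsed at all scales has asymptotic volume ratio zero [P, 11.4].
* **(F3)** On the Bryant steady soliton $ds^2+\rho^2g_{S^3}$, the function $\rho\rho_s$ has a positive limit at infinity (see e.g. [ACK]).
* **(F4)** For $k\geq3$, a complete steady gradient soliton of the form (1.1) with $Q\to1$ is homothetic to $\mathcal S_k$ [L, §2]. The appendix proves the case we use.

Theorem 3 also uses [A2, Theorem 12.1], which is stated in §8.

## 2. Equations and a curvature bound

Throughout, $k\ge2$. Set
$$\mathbf x=(\log a,\log b),\qquad \mathbf p=(p_1,p_2)=\mathbf x_s,\qquad \boldsymbol\kappa=b^{-2}(2Q^2,\,4-2Q^2).$$
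On pairs we use the inner product $\langle\mathbf u,\mathbf v\rangle=u_1v_1+2u_2v_2$ and the trace $\operatorname{tr}\mathbf u=u_1+2u_2$. The orbits have mean curvature $H=\operatorname{tr}\mathbf p$ and scalar curvature $S=\operatorname{tr}\boldsymbol\kappa$. We have
$$dS=-2\langle\boldsymbol\kappa,d\mathbf x\rangle,\qquad R=S-2H_s-H^2-|\mathbf p|^2.$$
With $\partial_t$ taken at a fixed point of $M_k$, the Ricci flow is
$$\mathbf x_t=\mathbf p_s+H\mathbf p-\boldsymbol\kappa,\qquad[\partial_t,\partial_s]=-(H_s+|\mathbf p|^2)\partial_s.\tag{2.1}$$
Hence $\mathbf p_t=\mathbf p_{ss}+H\mathbf p_s-|\mathbf p|^2\mathbf p-\boldsymbol\kappa_s$.

Following [A2], we use the scale-invariant quantities
$$U=a_s,\qquad V=Qb_s,\qquad z=b_s/Q=V/Q^2,\qquad W=U+2Q^2.$$
They are smooth even functions of $s$. Define
$$\mathcal L=\partial_s^2+(2p_2-p_1)\partial_s,\qquad\mathcal M=\partial_s^2+(3p_1-2p_2)\partial_s.$$
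From (2.1) we obtain
$$\begin{aligned}
b^2(\partial_t-\mathcal L)U&=-(2b_s^2+6Q^2)U+8Q^2V,\\
b^2(\partial_t-\mathcal L)V&=(8-10Q^2-2b_s^2)V+4Q^2U,\\
b^2(\partial_t-\mathcal L)Q^2&=8Q^2(1-Q^2)+4V(U-V).
\end{aligned}\tag{2.2}$$
These imply
$$b^2(\partial_t-\mathcal M)z=(4U-2V)(1-z^2),\tag{2.3}$$
$$b^2(\partial_t-\mathcal L)W=Q^2\big[16(1-Q^2)-2U(1-z)(3-z)+8Q^2z(1-z)\big].$$
When $0\le z\le1$ and $U\ge0$, the last identity gives
$$b^2(\partial_t-\mathcal L)W\ge8Q^2(2-W).\tag{2.4}$$
At $\Sigma$, equation (2.1) becomes
$$\tfrac{d}{dt}b_0^2=4(kz|_\Sigma-2).\tag{2.5}$$

Near $s=0$, the operator $\mathcal M$ is the radial Laplacian of $\mathbb R^4$ plus a smooth drift. So the maximum principle for $\mathcal M$ also holds at $\Sigma$.

**Lemma 2.1** (cf. [A2, §5]). *Condition* (I) *is preserved, with the same $A$.*

*Proof.* Fix a compact time interval. The curvature bound implies that $Q$ and $b^{-1}$ are bounded. By Riccati comparison, $\mathbf p$ is bounded on $\{s\ge1\}$. Thus the quantities above grow at most polynomially in $s$, and the linear equations below have bounded zeroth-order coefficients. The maximum principle applies, with barriers $\varepsilon e^{Ct}(1+s^2)^N$. On $\Sigma$ we have $Q=V=0$ and $U=W=k$.

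The term $4V(U-V)=2b^2p_2(Q^2)_s$ is a drift term, so $Q\le1$ is preserved. The system for $(U,V)$ is linear with nonnegative off-diagonal coefficients, so $U,V\ge0$ is preserved. Equation (2.3) is linear in $1-z$, so $z\le1$ is preserved.

Now $V\le1$, so the right side of the equation for $U$ is nonpositive where $U\ge A\ge2$. Thus $U\le A$ is preserved. Finally, (2.4) preserves $W\ge A^{-1}$. ∎

**Lemma 2.2.** *There is $K=K(A)$ such that a flow satisfying* (I) *on $[t_0,t_1]$ obeys*
$$|\mathrm{Rm}|\le K\max\{b^{-2},(t-t_0)^{-1}\}.$$

*Proof.* We adapt the blow-up argument of [A2, §7]. The radial sectional curvatures are $K_j=-\partial_sp_j-p_j^2$ for $j=1,2$. The other curvature components are constant multiples of
$$(Q^2-Uz)/b^2,\qquad(4-3Q^2-b_s^2)/b^2,\qquad(U-V)/b^2,$$
so they are $O(b^{-2})$.

Suppose the estimate fails with constant $N$, for a sequence of flows with $N\to\infty$. Among the points where it fails, choose one at which $|\mathrm{Rm}|$ is at least half of its supremum over those points. Rescale so that $|\mathrm{Rm}|=1$ there. At this base point $b^2\ge N$ and $t-t_0\ge N$. Moreover $|\mathrm{Rm}|\le4$ wherever $b^2\geq N/4$ and $t-t_0\ge N/4$.

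Since $|b_s|\le1$ and $|\partial_t\log b|\le C|\mathrm{Rm}|$, Shi's estimates bound all derivatives of curvature on
$$\Omega=\{b^2\ge N/2,\ t-t_0\ge N/2\}.$$
There $0\le p_2\le b^{-1}\to0$ and $\partial_sK_2$ is bounded. By interpolation, $K_2\to0$ uniformly on $\Omega$. So all curvature components except $K_1$ tend to zero, and $\partial_t\log b\to0$. Thus $\Omega$ contains arbitrarily large backward parabolic neighbourhoods of the base point, and $|K_1|$ is bounded below at that point.

If $a\to\infty$ at the base point, then $0\le p_1\le A/a\to0$ on the outward ray. The same interpolation gives $K_1\to0$, which is false. So $a$ is bounded at the base point. Moving inward we have $Q\to0$, and hence $a_s\ge1/(2A)$. Therefore $\Sigma$ is at bounded distance.

The totally geodesic fibres of $M_k\to\Sigma$ now subconverge to a complete nonflat ancient Ricci flow on $\mathbb R^2$ with bounded curvature and $a_s\ge A^{-1}$. It has nonnegative curvature by (F1). It has uniformly quadratic area growth, so it is noncollapsed by Bishop–Gromov. This contradicts (F2). ∎

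In particular, if the maximal time $T$ is finite, then $\liminf_{t\to T}b_0=0$. By (2.5), $b_0^2$ is Lipschitz, so $b_0\to0$.

## 3. Model points

We fix a flow satisfying (I) and treat two settings together.

* **Ancient setting.** The flow is ancient. Every sequence of space-time points is called *admissible*.
* **Finite-time setting.** The flow is maximal on $[0,T)$ with $T<\infty$. A sequence is *admissible* if $b(x_i,t_i)\to0$.

Given an admissible sequence, translate $t_i$ to $0$ and rescale so that $b(x_i,0)=1$. By Lemma 2.2 and Shi's estimates there is a fixed $\tau>0$ with the following property. On the *box* consisting of points within radial distance $\tau$ of $x_i$ and times in $(-\tau,0]$, we have $\frac12\le b\le2$, and all derivatives of curvature are uniformly bounded. If the box meets $\Sigma$, extend $a$ and $b$ by parity.

Since $a_{ss}=-K_1a$ and $b_{ss}=-K_2b$, the metric coefficients subconverge smoothly on the box. By the last inequality in (I), any zero of the limit of $a$ is simple, and so is a limit of zero sections. The limit is therefore a local Ricci flow of the same form.

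A *model point* is the base point of such a limit. We identify two model points if $(a,b)$ has the same infinite $s$-jet at both. Let $\mathcal P$ be the set of model points, with the topology of convergence of jets. Diagonal arguments show that:

* $\mathcal P$ is compact;
* every point of a limit box is, after rescaling, a model point.

Scale-invariant quantities are functions on $\mathcal P$. The second property gives the principle we take from [DG] and [A2]:

> **(★)** At a local maximum on $\mathcal P$ of a scale-invariant quantity $F$, we have $F_s=0$, $F_{ss}\le0$ and $F_t\ge0$.

In the ancient setting, every point of the flow is itself a model point.

**Lemma 3.1.** *On $\mathcal P$ we have $W\ge2$ and $4U-2V\ge z/2$. If $z=0$ at a model point, its box is part of the round shrinking cylinder.*

*Proof.* Since $W=k\ge2$ on $\Sigma$, a minimum of $W$ below $2$ would have $Q>0$. This contradicts (2.4) and (★).

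Next, $F=U-\frac23V$ satisfies
$$b^2(\partial_t-\mathcal L)F=-\big(2b_s^2+\tfrac{26}3Q^2\big)F+\tfrac{16}9(5Q^2-3)V.$$
Where $F<0$ we have $2(1-Q^2)\le U<\frac23Q^2$. So $Q^2>\frac34$ and the right side is positive. By (★), $F\ge0$. Hence
$$4U-2V\ge U\ge\max\{2(1-Q^2),\tfrac23zQ^2\}\ge z/2.$$

At a zero of $z$, equation (2.3) and (★) give $U=0$. Then $W\geq2$ gives $Q=1$. Since $z$ is a nonnegative supersolution by (2.3), the strong maximum principle shows that it vanishes on the whole box. So $a=b$ and $b_s=0$ there. ∎

## 4. The neck estimate

Define
$$\rho=(ab^2)^{1/3},\qquad q=\log Q\le0,\qquad Z=\rho_s=\tfrac13Q^{-2/3}(U+2V),\qquad w=\rho Z.$$
The function $Z:\mathcal P\to[0,\infty]$ is continuous. By Lemma 3.1, it vanishes exactly where $z$ does, namely at the cylinder. On $\{Z\le1\}$ the function $Q$ is bounded below.

Write $F'=\rho F_s$ and $PF=\rho^2(F_t-F_{ss})$. Put
$$Y=Z',\qquad J=w_s=Y+Z^2,\qquad G(q)=\tfrac13\big(4e^{2q/3}-e^{8q/3}\big).$$
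Then $S=6G/\rho^2$, $G=1+O(q^2)$, and $0\le G_q=O(|q|)$. Also $|\mathbf p|^2=H^2/3+\frac23q_s^2$.

Equation (2.1) becomes
$$\rho_t=\rho_{ss}+\frac{2(Z^2-G)}\rho,\qquad Pq=3Zq'+\tfrac92G_q,\qquad[\partial_t,\partial_s]=-\frac{3Y+\frac23q'^2}{\rho^2}\,\partial_s.\tag{4.1}$$
Set $E=\frac23wq_s^2+2G_qq_s$. Differentiating (4.1) gives
$$PZ=Z\big(2G+Y-2Z^2-\tfrac23q'^2\big)-2G_qq',\tag{4.2}$$
$$w_t=w_{ss}-\frac{w\,w_s}{\rho^2}+\frac{w^3}{\rho^4}-E,\tag{4.3}$$
$$PJ=-ZJ'-4Y^2-\tfrac23q'^2J-\rho^2E_s.\tag{4.4}$$
The advantage of $\rho$ over $b$ is that $q$ enters (4.2)–(4.4) only quadratically.

**Proposition 4.1.** *There are $\delta\in(0,1)$ and $C$ such that, at every model point with $Z\le\delta$,*
$$|q|\le CZ^6,\qquad|J|\le CZ^4,\qquad-\tfrac32Z^2\le Z'\le-\tfrac12Z^2.$$

*Proof.* We work on $\{Z\le1\}\subset\mathcal P$, where all scale-invariant derivatives of $Z$ and $q$ are bounded. By compactness, any continuous quantity that vanishes at the cylinder is $o(1)$ as $Z\to0$.

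Since $p_1,p_2\ge0$, we have $|q'|=\rho|p_1-p_2|\le3Z$. A nonnegative function $\phi$ with bounded $C^2$ norm on a fixed interval satisfies $\phi_s^2\le C\phi$ at the midpoint. Applying this to $Z$ and to $-q$ gives
$$Y^2\le CZ,\qquad q'^2\le C|q|.\tag{4.5}$$
Equations (4.1), (4.2) and (4.4) now yield
$$P(-q)\le3Z|q'|,\qquad PJ=-ZJ'-4Y^2+O(|q|+Z|q'|),\tag{4.6}$$
$$P(Z^\gamma)=\gamma Z^\gamma\big(2+o(1)-(\gamma-1)Y^2/Z^2\big)\qquad(Z>0).\tag{4.7}$$
Call an exponent $\gamma\ge1$ *good* if $(\gamma-1)Y^2\le Z^2$ whenever $Z$ is sufficiently small.

*Claim.* Let $\gamma$ be good, and let $F$ be one of $-q$, $J$, $-J$. If $PF\le C(Z^\gamma+Z|F'|)$ for small $Z$, then $F\le\Lambda Z^\gamma$ for small $Z$ and some constant $\Lambda$.

To prove this, use (4.7) and $Y=o(1)$ to choose $\varepsilon,c>0$ such that
$$P(Z^\gamma)-CZ|(Z^\gamma)'|\ge cZ^\gamma\qquad\text{on }\{0<Z\le\varepsilon\}.$$
Choose $\Lambda>C/c$ with $F\le\Lambda Z^\gamma$ on $\{Z=\varepsilon\}$. Note that $F=0$ on $\{Z=0\}$. So a positive maximum of $F-\Lambda Z^\gamma$ on the compact set $\{Z\le\varepsilon\}$ would have $0<Z<\varepsilon$. There (★) gives $F'=\Lambda(Z^\gamma)'$ and
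$$0\le P(F-\Lambda Z^\gamma)\le(C-\Lambda c)Z^\gamma<0.$$
This contradiction proves the claim.

By (4.6) and the claim, $q=O(Z^\gamma)$ for every good $\gamma$. We now bootstrap.

1. The exponent $1$ is good. By (4.5) and (4.6), $PJ+ZJ'=O(Z)$. Hence $J=O(Z)$ and $Y=O(Z)$.
2. Therefore some $\gamma\in(1,2)$ is good, and $PJ+ZJ'=O(Z^\gamma)$. Hence $J=O(Z^\gamma)$ and $Y=o(Z)$.
3. Now every exponent is good. Thus $q=O(Z^6)$, and $q'=O(Z^3)$ by (4.5). So $PJ+ZJ'=-4Y^2+O(Z^4)$.
4. The claim with $\gamma=2$ gives $J=O(Z^2)$, and so $Y=O(Z^2)$. The claim with $\gamma=4$ then gives $J=O(Z^4)$.

Finally, $Z'=J-Z^2$. ∎

## 5. A conserved length scale

In §§5–7 we assume $k\ge3$.

**Lemma 5.1.** *There is $\Lambda$ such that each time slice contains a point with*
$$Z=\delta,\qquad b\le\Lambda b_0,\qquad s\le\Lambda b_0.$$
*In the finite-time setting, this is asserted for $t$ close to $T$.*

*Proof.* We first find a point satisfying the first two conditions. Suppose this fails. Since $Z=\infty$ on $\Sigma$, there are times $t_i$ and numbers $\Lambda_i\to\infty$ such that $Z>\delta$ on $\{b\le\Lambda_ib_0\}$ at time $t_i$. In the finite-time setting $t_i\to T$, and we decrease $\Lambda_i$ so that $\Lambda_ib_0(t_i)\to0$.

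Any sequence of points in these sets is admissible. By Lemma 3.1, $z\ge c>0$ on them for large $i$. Since $(b^2)_s=2za$ and $a$ is nondecreasing, there is $x_i$ with $b(x_i,t_i)=\Lambda_ib_0(t_i)$.

Rescale so that $t_i=0$ and $b(x_i,0)=1$. Along a subsequence there is $\tau\in(0,\frac14]$ such that $Z(x_i,t)>\delta/2$ and $\frac12\le b(x_i,t)\le2$ for $t\in[-\tau,0]$. Let $D_i$ be the compact region enclosed by the orbit of $x_i$, over this time interval. Any sequence of points in the $D_i$ is admissible.

For large $i$ we have $Z>\delta/2$ throughout $D_i$. Otherwise $D_i$ would contain a point with $Z=\delta/2$ and $Z'\ge0$, and a limit of such points contradicts Proposition 4.1. Lemma 3.1 and (2.3) now show that $\zeta=1-z\in[0,1]$ satisfies
$$b^2(\partial_t-\mathcal M)\zeta\le-c\zeta\qquad\text{on }D_i,$$
with $c>0$ independent of $i$.

Let $B=\big(b^2/(t+\tau)\big)^\gamma$ with $0<\gamma<1$. The function
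$$b^2(\partial_t-\mathcal M)\log b=2Q^2-4-2Uz+4b_s^2\tag{5.1}$$
is bounded. Hence $b^2(\partial_t-\mathcal M)B\ge-C\gamma B$ wherever $B\le1$. Also $B\ge1$ on the orbit of $x_i$, and $B\to\infty$ as $t\searrow-\tau$.

Fix $\gamma<c/C$. At a positive maximum of $\zeta-B$ we would have $B<\zeta\le1$ and $0\le-c\zeta+C\gamma B$, which is impossible. So $\zeta\le B$. By (2.5) and $k\ge3$,
$$\tfrac d{dt}b_0^2\ge4-4k\,(2b_0^2/\tau)^\gamma\qquad\text{on }[-\tau/2,0].$$
But $b_0(0)^2=\Lambda_i^{-2}\to0$. Going backward in time, $b_0^2$ therefore decreases at rate at least $2$ and reaches zero within this interval. This is a contradiction.

It remains to bound $s$ at the innermost point with $Z=\delta$. Between that point and $\Sigma$ we have $z\ge c$. By (I), $a_s\ge1/(2A)$ wherever $a\le b_0/(2\sqrt A)$, so $a\ge cb_0$ for $s\ge b_0$. Integrating $(b^2)_s=2za$ gives $s\le Cb_0$. ∎

**Lemma 5.2.** *Consider a flow all of whose points are model points, and all of whose slices satisfy the conclusion of Lemma 5.1. On each slice, $\rho\to\infty$ and $w\to w_\infty$ as $s\to\infty$. The limit $w_\infty$ is independent of time, and*
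$$C^{-1}w_\infty\le b_0(t)\le Cw_\infty.$$
*Moreover, where $\rho\ge\Lambda b_0$ we have $Z\le\delta$ and*
$$|w/w_\infty-1|+|q|\le Cw_\infty^2/\rho^2.$$

*Proof.* Let $\rho_*$ be the value of $\rho$ at the point given by Lemma 5.1. Since $Q$ is bounded below there, $C^{-1}b_0\le\rho_*\le\Lambda b_0$. Beyond this point, Proposition 4.1 gives $0<Z\le\delta$ and
$$-\frac32\le\frac{d\log Z}{d\log\rho}\le-\frac12,\qquad\frac{d\log w}{d\log\rho}=\frac J{Z^2}=O(Z^2).$$
If $\rho$ were bounded, then $Z=\rho_s$ would be bounded below, which is absurd. So $\rho\to\infty$ and $Z^2\le\delta^2\rho_*/\rho$.

The second equation is therefore integrable. Thus $w$ has a limit and is everywhere comparable to $\rho_*$ on this end. Substituting $Z=w/\rho$ and integrating from infinity gives the stated estimates.

Finally, (4.3) gives $|w_t|\le C/\rho$ on the end. On a compact time interval, $\rho\to\infty$ uniformly at spatial infinity. Hence $w_\infty$ is constant. ∎

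## 6. Proof of Theorem 2

Extend the ancient flow to its maximal time interval. By Lemma 2.1 it still satisfies (I), so §§3–5 apply in the ancient setting. Lemmas 5.2 and 2.2 give a uniform curvature bound, so the flow is eternal. Rescale so that $w_\infty=1$.

On the end we use the coordinate $r=\rho^2\ge r_0$, for a large fixed $r_0$. Thus $\partial_s=2w\partial_r$. By Lemma 5.2, $w\to1$ and $q\to0$ as $r\to\infty$, uniformly in $t\in\mathbb R$. All $r$-derivatives of $w$ and $q$ are uniformly bounded.

Call a function *small* if, for every $\theta<1$, it is $O(e^{-\theta r})$ uniformly in $t$.

### Step 1. Exponential approach to the Bryant soliton

Let $D$ denote the time derivative at fixed $r$. By (4.1), $r_t=2w_s+2w^2/r-4G$. Equations (4.1) and (4.3) become
$$\begin{aligned}
Dq&=4w^2q_{rr}+(4G+4w^2/r)\,q_r+\frac{9G_q}{2r},\\
Dw&=4w^2w_{rr}+(4G-4w^2/r)\,w_r+\frac{w^3}{r^2}-E.
\end{aligned}\tag{6.1}$$

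Bars denote quantities on the Bryant soliton, scaled using (F3) so that $\bar w\to1$. The function $\bar w(r)$ is a stationary solution of (6.1) with $q=0$. This reads $\bar w_{rr}+(1+o(1))\bar w_r=O(r^{-2})$. So $\bar w_r$ and $\bar w_{rr}$ are $O(r^{-2})$, and all derivatives of $\bar w$ are bounded.

**Lemma 6.1.** *The functions $q$ and $w-\bar w$ are small, as are all their $r$-derivatives.*

*Proof.* Let $\mathcal H=D-\alpha\partial_r^2-\beta\partial_r-c$, where $\alpha,\beta\to4$ uniformly and $c\le Cr^{-2}$. Suppose that $F$ is bounded, that $F\to0$ uniformly as $r\to\infty$, and that $|\mathcal HF|\le Ce^{-\theta r}$ for some $\theta\in(0,1)$. We claim that $F=O(e^{-\theta r})$.

Put $\phi=1+r^{-1/2}$. For $r\ge r_1$, with $r_1$ large,
$$\mathcal He^{-\theta r}\ge2\theta(1-\theta)e^{-\theta r},\qquad\mathcal H\phi\ge r^{-3/2}.$$
Given $\varepsilon>0$, take any $r_2$ so large that $|F|\le\varepsilon$ at $r=r_2$, and put $\eta=\frac12r_2^{-3/2}$. The comparison principle on $[r_1,r_2]\times[t_1,\infty)$ gives
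$$|F|\le C'e^{-\theta r}+\varepsilon\phi+(\sup|F|)\,e^{-\eta(t-t_1)}\phi,$$
with $C'$ independent of $\varepsilon$, $r_2$ and $t_1$. Letting $t_1\to-\infty$, then $r_2\to\infty$, then $\varepsilon\to0$ proves the claim.

Apply the claim first to $q$. Its equation has $c=9G_q/(2rq)\le0$ and no source. So $q$ is small, and by interpolation so are its derivatives.

Next apply it to $w-\bar w$. Subtracting the two equations gives
$$c=4(w+\bar w)\Big(\bar w_{rr}-\frac{\bar w_r}r\Big)+\frac{w^2+w\bar w+\bar w^2}{r^2}=O(r^{-2}),$$
with the small source $4(G-1)\bar w_r-E$. Interpolation again handles the derivatives. ∎

Compare [BL], where decay at some exponential rate is obtained without symmetry. Below we need a rate $\theta>\frac12$.

### Step 2. A potential function

At each time, let $u$ be the smooth radial solution of
$$4\Delta u=(R+4)u,\qquad u|_\Sigma=1.$$
It exists by solving a Dirichlet problem on a tube around $\Sigma$ and continuing the linear ODE. By (F1), it is positive and nondecreasing in $s$. Define
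$$f=-2\log u,\qquad m=H-f_s,\qquad h=\mathrm{Ric}+\nabla^2f.$$
The function $n=-f_s\ge0$ vanishes on $\Sigma$ and satisfies $2n_s+n^2+2Hn=R+4$. So $n$ is uniformly bounded. The same equation can be written
$$2m_s+m^2=4+S-|\mathbf p|^2.\tag{6.2}$$
The radial and tangential eigenvalues of $h$ are
$$h_0=-m_s-|\mathbf p|^2,\qquad\mathbf h=(h_1,h_2)=\boldsymbol\kappa-\mathbf p_s-m\mathbf p,\tag{6.3}$$
and $|h|^2=h_0^2+|\mathbf h|^2$.

On the Bryant soliton, define $\bar m$ using the soliton potential, so that $\bar h=0$. The equation $\bar{\mathbf h}=0$ reads $\bar m\bar w=2-\bar J+2\bar Z^2$, so $\bar m\to2$. The function $\bar m$ satisfies (6.2) with $4$ replaced by the constant $\bar R+|\nabla\bar f|^2$. Since $\bar m_s=-|\bar{\mathbf p}|^2\to0$, that constant equals $4$.

In the coordinate $r$, equation (6.2) is
$$m_r=\Phi(m,w,r)+O(q^2+q_r^2),\qquad\Phi=\frac{4+6/r-3w^2/r^2-m^2}{4w}.\tag{6.4}$$
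Also $\bar m_r=\Phi(\bar m,\bar w,r)$. Hence
$$(m-\bar m)_r+\frac{m+\bar m}{4w}(m-\bar m)\quad\text{is small.}$$
Since $m\ge0$, the coefficient is at least $\frac13$ for large $r$. So $m-\bar m\to0$ uniformly. The coefficient then tends to $1$, so $m-\bar m$ and its $r$-derivative are small. By (6.3) and Lemma 6.1, $h$ is small.

Choose $\bar\psi(r)$ with $\bar\psi_r=\bar m/(2\bar w)$, and note that $\bar\psi_r\to1$. At each time, let $\psi$ be the function with $\psi_s=m$ and $\psi-\bar\psi\to0$ at infinity. Then $\psi-\bar\psi$ is small, and $e^\psi$ is a positive multiple of $ab^2e^{-f}$. Set
$$I(t)=\int_0^\infty|h|^2e^\psi\,ds.$$

### Step 3. The renormalized energy

Define
$$\mathcal E_r(t)=e^{\bar\psi(r)}\big(m(r,t)-\bar m(r)\big).$$

**Proposition 6.2.** *As $r\to\infty$, $\mathcal E_r$ converges uniformly on $\mathbb R$ to a bounded function $\mathcal E$, and*
$$\mathcal E(t_2)-\mathcal E(t_1)=\int_{t_1}^{t_2}I(t)\,dt.$$

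*Proof.* At $(\bar m,\bar w,r)$ we have
$$\Phi_m=-\frac{\bar m}{2\bar w}=-\bar\psi_r,\qquad\Phi_w=-\frac{\bar m_s+|\bar{\mathbf p}|^2}{2\bar w^2}=0.$$
So the linear terms cancel when we expand $\partial_r\mathcal E_r$ using (6.4). Taking $\theta=\frac34$ gives
$$|\partial_r\mathcal E_r|\le Ce^{\bar\psi}\big(|m-\bar m|^2+|w-\bar w|^2+q^2+q_r^2\big)\le Ce^{-r/4}.$$
Since $\mathcal E_{r_0}$ is bounded, this proves uniform convergence and boundedness.

Next we derive a local form of Perelman's monotonicity formula [P, §1]. Let $N=\partial_t-f_s\partial_s$. By (2.1) and (6.3),
$$N\mathbf x=-\mathbf h,\qquad[N,\partial_s]=h_0\partial_s,\qquad N\mathbf p=-\mathbf h_s+h_0\mathbf p,\qquad NS=2\langle\boldsymbol\kappa,\mathbf h\rangle.$$
Applying $N$ to (6.2) gives
$$(Nm)_s+m\,Nm=\langle\boldsymbol\kappa,\mathbf h\rangle+\langle\mathbf p,\mathbf h_s\rangle+h_0^2.$$
By (6.3), this is equivalent to
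$$\partial_s\Big[e^\psi\big(Nm-\langle\mathbf p,\mathbf h\rangle\big)\Big]=|h|^2e^\psi.\tag{6.5}$$

Near $\Sigma$, both $m$ and $p_1$ equal $s^{-1}$ plus a smooth odd function. Also $Ns=-h_0s+O(s^3)$, and $h_0=h_1$ on $\Sigma$ by symmetry. Hence $Nm-\langle\mathbf p,\mathbf h\rangle=O(s)$. So there is no boundary term at $\Sigma$ when (6.5) is integrated.

Since $Nr/r_s=-\operatorname{tr}\mathbf h/H$, we have $D=N+(\operatorname{tr}\mathbf h/H)\partial_s$. Let $\mathbf p^\circ=q_s(\frac23,-\frac13)$ be the trace-free part of $\mathbf p$. Integrating (6.5) and using $m_s=-h_0-|\mathbf p|^2$, we obtain
$$Dm=e^{-\psi}\int_0^s|h|^2e^\psi\,ds+\langle\mathbf p^\circ,\mathbf h\rangle-\frac{(h_0+|\mathbf p^\circ|^2)\operatorname{tr}\mathbf h}{H}.$$
The last two terms are at least quadratic in small quantities, and $H^{-1}=r/(3w)$. Therefore
$$\frac{d}{dt}\mathcal E_r=e^{\bar\psi-\psi}\int_0^{s(r,t)}|h|^2e^\psi\,ds+O(e^{-r/4}).$$
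Integrate in time and let $r\to\infty$. ∎

### Step 4. Conclusion

Since $\mathcal E$ is bounded, $\int_{\mathbb R}I\,dt<\infty$. Choose $t_i^\pm\to\pm\infty$ with $I(t_i^\pm)\to0$.

The function $b_0$ is bounded above and below, and all curvature derivatives are bounded. So the warping functions of $g(t_i^\pm)$ subconverge smoothly to those of complete metrics $g^\pm$ on $M_k$. By Lemmas 5.1 and 5.2, both limits satisfy $Q\to1$ and $w\to1$. In particular $b^2\sim2s$.

The functions $u$ and $e^\psi$ also subconverge locally smoothly, and the limit of $e^\psi$ is positive off $\Sigma$. Since $I(t_i^\pm)\to0$, both limits have $h=0$. They are thus steady gradient solitons, with $R+|\nabla f|^2=4$ by (6.2).

By (F4), $g^+$ and $g^-$ are homothetic to $\mathcal S_k$. The condition $w\to1$ fixes the scale, so $g^+=g^-$. Since $m$ is determined by the metric, $\mathcal E_r(t_i^+)-\mathcal E_r(t_i^-)\to0$ for each fixed $r$. Uniform convergence then gives $\mathcal E(t_i^+)-\mathcal E(t_i^-)\to0$.

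By Proposition 6.2, $\int_{\mathbb R}I\,dt=0$, so $h\equiv0$. By (F4), every slice is the same multiple of $\mathcal S_k$. This proves Theorem 2. ∎

## 7. Proof of Theorem 1

We work in the finite-time setting, where $b_0\to0$. Take any sequence $t_i\nearrow T$ and set
$$g_i(t)=b_0(t_i)^{-2}\,g\big(t_i+b_0(t_i)^2t\big).$$
Since $b_0$ need not be monotone, we must first show that the limit is ancient.

By (2.5), the rescaled functions $b_0^2$ are uniformly Lipschitz. They subconverge to a continuous function on $(-\infty,0]$ that equals $1$ at $0$. Let $(-\ell,0]$ be the maximal interval on which this limit is positive. By Lemma 2.2, the $g_i$ subconverge on this interval to a flow on $M_k$ satisfying (I).

Every point of the limit is a model point. The conclusion of Lemma 5.1 passes to the limit because of its distance bound. By Lemma 5.2, $b_0$ is bounded below on $(-\ell,0]$. Hence $\ell=\infty$.

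By Theorem 2 the limit is $\mathcal S_k$, with $b_0\equiv1$. Since the sequence $t_i$ was arbitrary, we have convergence as $t\nearrow T$. The scale-invariant quantity $\frac d{dt}b_0^2$ tends to its value on the soliton, which is zero. Thus $b_0^2=o(T-t)$.

Now let $b(x_i,t_i)\to0$. If $b(x_i,t_i)/b_0(t_i)$ is bounded, then $x_i$ stays at bounded rescaled distance from $\Sigma$, because $b\to\infty$ on $\mathcal S_k$. This gives the first case.

Suppose instead that the ratio tends to infinity, and fix $\varepsilon\in(0,\delta)$. Since $Z\to0$ at infinity on $\mathcal S_k$, for large $i$ there is a point between $\Sigma$ and $x_i$ with $Z<\varepsilon$. If $Z(x_i,t_i)\ge\varepsilon$, some intermediate point has $Z=\varepsilon$ and $Z'\ge0$. Such points form an admissible sequence, so Proposition 4.1 excludes them for large $i$.

Therefore $Z(x_i,t_i)\to0$. By Lemma 3.1, the rescaled flows converge to the cylinder on the box around $(x_i,t_i)$. Boxes have a fixed size relative to $b$. Repeating the argument at the other points of the box therefore extends the convergence to all of $\mathbb R\times(-\infty,0]$, with limit $a^2=b^2=1-4t$. ∎

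## 8. Proof of Theorem 3

Let $k=2$. By [A2, Theorem 12.1], every admissible sequence in an Appleton flow has a subsequence of one of the following types. The conditions are evaluated at $(x_i,t_i)$.

| Type | Condition | Blow-up limit |
|---|---|---|
| (i) | $b/b_0$ bounded | Eguchi–Hanson |
| (ii) | $b/b_0\to\infty$ and $b_s\to1$ | $\mathbb R^4/\mathbb Z_2$ |
| (iii) | $b/b_0\to\infty$ and $\lim b_s\in(0,1)$ | Bryant$/\mathbb Z_2$ |
| (iv) | $b/b_0\to\infty$ and $b_s\to0$ | $\mathbb R\times\mathbb{RP}^3$ |

Type (i) occurs, by taking $x_i\in\Sigma$. On the Bryant soliton, $b_s$ takes every value in $(0,1)$. So if type (iii) occurs, a diagonal argument produces types (ii) and (iv). Suppose, for a contradiction, that type (iii) does not occur.

Consider the two hyperkähler defects
$$\zeta=1-z,\qquad X=\frac{2-U-Q^2}{Q^2}.$$
Both are smooth across $\Sigma$, because $k=2$.

**Step 1. The defects tend to zero uniformly as $b\to0$.** A type (i) limit is static. By (2.5), $z=1$ on $\Sigma$, so $z\equiv1$ by (2.3) and the strong maximum principle. Then (2.1) gives $0=bb_t=-2Q^2X$. Thus $b_s=Q$ and $bQ_s=2(1-Q^2)$, and hence $b_s\to1$ at infinity.

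It follows that type (iv) cannot occur either. Otherwise the intermediate value theorem would give an admissible sequence with $b/b_0\to\infty$ and $b_s=\frac12$, which is of type (iii).

At a model point of type (ii) we have $z=Q=1$. Since $Q\le1$, also $Q_s=0$, so $U=V=1$. Hence $\zeta=X=0$ on all of $\mathcal P$, which proves Step 1.

**Step 2. A power bound.** By (2.2) and (2.3),
$$\begin{aligned}
b^2(\partial_t-\mathcal M)\zeta&=-(4U-2V)(1+z)\,\zeta,\\
b^2(\partial_t-\mathcal M)X&=-\big[8-4Q^2+4z(U-V)\big]X+(2U+4Q^2)\zeta^2.
\end{aligned}\tag{8.1}$$
When $\zeta=X=0$, the coefficients of $-\zeta$ and $-X$ are $16-12Q^2\ge4$. By Step 1 we may therefore choose $b_1<b_0(0)$ such that, on $\{b\le b_1\}$, both coefficients are at least $1$, $z\ge\frac12$ and $|X|\le1$.

Since $(b^2)_s=2za$, this region is compact over each compact time interval. It does not meet $t=0$, so its parabolic boundary lies in $\{b=b_1\}$.

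By (5.1), there is $\gamma>0$ with $b^2(\partial_t-\mathcal M)b^\gamma\ge-\frac12b^\gamma$. Compare first $\zeta$, and then $X$, with large multiples of $b^\gamma$. This gives
$$\zeta\le Cb^\gamma,\qquad X\le Cb^\gamma\qquad\text{on }\{b\le b_1\}.$$

**Step 3. The sharp bound.** Put $\omega=\zeta/b^2\ge0$ and $\mathcal N=\mathcal M+4p_2\partial_s$. From (5.1) and (8.1),
$$b^2(\partial_t-\mathcal N)\omega=Q^2(4X+2z\zeta)\,\omega\le C_1b^\gamma\omega,$$
$$b^2(\partial_t-\mathcal N)b^\gamma=\gamma b^\gamma\big(2Q^2-4-2Uz-\gamma b_s^2\big)\le-2\gamma b^\gamma.$$
Choose $b_2\le b_1$ with $\gamma b_2^{-\gamma}>C_1$. On $\{b\le b_2\}$, the function $B=2-(b/b_2)^\gamma$ lies in $[1,2]$ and satisfies
$$b^2(\partial_t-\mathcal N)B>C_1b^\gamma B.$$
The maximum principle applied to $\omega/B$ gives $\omega\le2b_2^{-2}$ there.

By (2.5), for $t$ close to $T$,
$$\tfrac d{dt}b_0^2=-8\zeta|_\Sigma\ge-16\,b_2^{-2}\,b_0^2.$$
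So $b_0$ cannot tend to zero in finite time. This contradiction proves Theorem 3. ∎

## Appendix. Uniqueness of the soliton

For completeness we prove the case of (F4) used in §6. The result is not new. Law [L] also argues by comparison in the variable $Q^2$.

Consider a steady gradient soliton (1.1) with radial potential $f$, such that $\lambda=R+|\nabla f|^2>0$, $Q\to1$ and $b^2\sim Cs$. The soliton $\mathcal S_k$ has these properties. With $m=H-f_s=\psi_s$, the soliton equations give
$$\mathbf p_s=\boldsymbol\kappa-m\mathbf p,\qquad m_s=-|\mathbf p|^2,\qquad m^2=\lambda+S+|\mathbf p|^2,\qquad(e^\psi f_s)_s=-\lambda e^\psi.$$
In particular $(e^\psi q_s)_s=-4e^\psi(1-Q^2)/b^2$. Together with $Q\to1$, the maximum principle gives $Q<1$ and $q_s>0$. The equations then show that $p_2>0$ and $m\ge H$, that $m$ decreases to some $m_\infty>0$, and that $p_1\to0$.

The positive function $\nu=-q_s/q$ satisfies
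$$\nu_s=\nu^2-m\nu-\epsilon(s),\qquad\epsilon(s)=\frac{4(1-Q^2)}{b^2|q|}\sim\frac8{b^2}.$$
If $\nu\le m_\infty$ somewhere, then $\nu$ becomes negative, since $\int^\infty\epsilon\,ds=\infty$. If $\limsup\nu>m_\infty$, then $\nu$ blows up at finite $s$. Hence $\nu\to m_\infty$.

Use $x=Q^2\in[0,1)$ as the independent variable, and set
$$y=\frac1{xb^2q_s^2},\qquad\xi=\frac{p_2}{xq_s},\qquad\chi=\frac{m-p_1}{xq_s}.$$
These functions are smooth at $x=0$. They satisfy $y(0)=k^{-2}$, $\chi\ge2\xi>0$, and $(1-x)\chi\to2$ as $x\to1$. The equations become
$$\begin{aligned}
y_x&=\chi y+4(1-x)y^2,\\
(x\xi)_x&=\big(2-x+2x(1-x)\xi\big)y,\\
\chi_x&=\tfrac12\chi^2+\chi\xi-\xi^2+\big(2(1-x)\chi-1\big)y.
\end{aligned}$$
Let $\Theta=(1-x)\chi$. Wherever $\Theta\le\frac12$, we have $\Theta_x\le\chi(\frac34\Theta-1)<0$. Since $\Theta\to2$, it follows that $\Theta>\frac12$ everywhere.

Thus all partial derivatives of the right sides with respect to $(y,\xi,\chi)$ are nonnegative along any such solution. The right sides are quadratic, so the difference $(\hat y,\hat\xi,\hat\chi)$ of two solutions satisfies a linear system with nonnegative coefficients.

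We have $\hat y(0)=0$, and we may assume $\hat\chi(0)\ge0$. Write the system in integral form, with $\hat\xi=x^{-1}\int_0^x(\cdots)$. On a short interval it is a contraction in the norm $\sup(|\hat y|+|\hat\chi|+\varepsilon|\hat\xi|)$ for small $\varepsilon$, and it preserves nonnegativity. So the differences are nonnegative on $[0,1)$, and they vanish identically if $\hat\chi(0)=0$.

If $\hat\chi(0)>0$, then $\hat\chi_x\ge\frac12(\chi_1+\chi_2)\hat\chi$ gives $\hat\chi\ge c(1-x)^{-3/2}$ near $x=1$. This contradicts $(1-x)\chi_j\to2$. So the two solutions agree. Finally, $(\log b)_x=\xi/2$ and $s_x=\frac12b\sqrt{y/x}$ determine the metric up to scale. ∎
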